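\documentclass[a4paper,12pt]{amsart}

\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lema}[teo]{Lemma}
\newtheorem{defnc}[teo]{Definition}
\newtheorem{coro}[teo]{Corollary}
\newtheorem{example}[teo]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fol}{\mathcal{F}}
\newcommand{\rme}{\mathrm{e}}

\begin{document}

\title[Separatrices of semicomplete vector fields]{Separatrices and second jets of semicomplete vector fields in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is proved that every semicomplete holomorphic vector field on $(\C^3,0)$ with an isolated singular point has a
separatrix. As a consequence its second jet does not vanish, which answers a question of Ghys in dimension three.
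This applies, in particular, to all isolated zeros of holomorphic vector fields on compact complex threefolds. We also
show that all formal separatrices converge when the linear part is nilpotent, and that this may fail otherwise.
\end{abstract}

\maketitle

\section{Introduction}

A holomorphic vector field on an open set $U$ is called semicomplete if its solutions are single-valued functions of
time for as long as they remain in $U$, cf. Definition~\ref{defsc}. The notion was introduced by Rebelo in \cite{R}.
Complete vector fields are semicomplete and the property passes to open subsets. It therefore makes sense for germs,
and it restricts the singular points that can occur for a vector field on a compact complex manifold.

In dimension~$2$ these restrictions are well understood, see \cite{R}, \cite{G-R}, \cite{Gu-R}. The starting point is
Rebelo's theorem that the second jet of a semicomplete vector field never vanishes at an isolated singular point. It is
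proved by restricting the vector field to a separatrix, i.e. to a germ of invariant analytic curve through the singular
point, whose existence is guaranteed by the Camacho-Sad theorem \cite{C-S}. Ghys asked whether the statement about
second jets holds in higher dimensions. His question, also known as Ghys's conjecture, is discussed in \cite{R-R1} and in
\cite[Section~6]{R-R3}, along with its bearing on automorphism groups of compact manifolds.

The $2$-dimensional argument breaks down already on $(\C^3,0)$, where G\'omez-Mont and Luengo \cite{GM-L} found vector
fields without separatrices. The strongest result known to us in this dimension is due to Rebelo and Reis \cite{R-R1}:
the answer is affirmative for vector fields on a compact threefold whose automorphism group has dimension at
least~$2$. The same authors observe in \cite{R-R3} that the examples of \cite{GM-L} are not semicomplete, and they raise the
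possibility that semicomplete vector fields always have separatrices. Here both questions are settled in dimension~$3$,
with no additional assumption.

\begin{teo}\label{teosep}
Let $X$ be a semicomplete holomorphic vector field on $(\C^3,0)$ with an isolated singular point at the origin. Then
$X$ has a separatrix.
\end{teo}

\begin{teo}\label{teoghys}
For $X$ as above, the second jet of $X$ at the origin is not zero. If the first jet is zero, then all separatrices of
$X$ are smooth.
\end{teo}

Throughout the paper, the zero matrix counts as nilpotent. For complete vector fields we obtain the following global
statement.

\begin{coro}\label{cororational}
Let $X$ be a complete holomorphic vector field on a complex manifold of dimension~$3$. Every isolated zero of $X$ with
nilpotent linear part lies on an invariant rational curve. In particular, if the manifold is Stein, then $X$ has a
non-zero eigenvalue at each isolated zero.
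\end{coro}

The plan of the proof has a parallel in the work of Pinheiro and Reis on completely integrable foliations
\cite[Section~3]{P-R}. To find dicritical invariant surfaces, they proceed in two steps. First, saddle-nodes on the
exceptional divisor are ruled out: a formal separatrix is followed by an actual leaf, and the integrability assumption
can be tested on this leaf. Next, an index count forces the eigenvalues at some singular point to have signs that
produce the desired invariant set. They work with a single blow-up and suggest carrying the argument over to a full
resolution. Our proof has two similar steps, on a full resolution and with semicompleteness in the place of complete integrability.

Each step requires a new tool. Semicompleteness can only be tested on a leaf that stays near the singular point while
time makes a whole turn, so that solutions on small sectors are of no use. We construct a loop in the time plane along
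which two exponentials of order less than~$1$ can be controlled at once (Proposition~\ref{propwild}). The closest earlier
argument is in \cite{R-R2}, where asymptotic expansions and semicompleteness are combined to study certain nilpotent
singular points. In the second step, the Baum-Bott formula is replaced by a computation of the Poincar\'e-Hopf index
which is insensitive to the combinatorics of the divisor (Lemma~\ref{lemmaindex}). The first step also yields:

\begin{teo}\label{teoformal}
Let $X$ be as in Theorem~\ref{teosep} and assume that its linear part is nilpotent. Then every formal separatrix of $X$
is convergent.
\end{teo}

The assumption on the linear part cannot be dropped. This is shown in Example~\ref{exsaddle} by a device of
\cite{P-R}, which consists of adding saddle variables that drive the leaves out of a fixed neighborhood. The same
example shows that Theorem~\ref{teoghys} does not come with a bound on the Milnor number.

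The dimension is used through the resolution theorem of McQuillan and Panazzolo, through the fact that at most two
exponentials occur, and through Seidenberg's theorem on formal central surfaces. Ghys's question in dimension at
least~$4$ is not settled here.

\section{On formal separatrices}\label{formal}

It is convenient to phrase semicompleteness in terms of loops.

\begin{defnc}\label{defsc}
A holomorphic vector field $X$ on $U$ is semicomplete if, for every closed piecewise $C^1$ path
$t : [\theta_0,\theta_1] \to \C$, every solution $x : [\theta_0,\theta_1] \to U$ of $x' = t' X(x)$ satisfies
$x(\theta_0) = x(\theta_1)$. A germ is semicomplete if it has a semicomplete representative.
\end{defnc}

This is equivalent to the definition by maximal domains in \cite{R}: the maximal domain of the solution through $p$ is
the set of times that can be reached from $p$ without leaving $U$. If $x$ is as in the definition, then all nearby
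solutions are closed as well. Differentiating with respect to the initial condition, we get
\begin{equation}\label{variation}
\xi' = t' \, DX(x) \, \xi \quad \Longrightarrow \quad \xi(\theta_0) = \xi(\theta_1) \, .
\end{equation}
Recall also that a non-zero semicomplete germ on $(\C,0)$ of order at least~$2$ is conjugate to
$u^2 \partial/\partial u$, see \cite{R}, \cite{G-R}. This constraint applies to separatrices, but it need not apply to
formal ones.

\begin{example}\label{exsaddle}
{\rm For $q \geq 1$ consider, on the unit polydisc, the vector field
\[
-\frac{u^{q+1}}{q} \frac{\partial}{\partial u} + (y - u^q) \frac{\partial}{\partial y} - (z + u^q) \frac{\partial}{\partial z} \, .
\]
It is linear on the invariant plane $\{u = 0\}$. Elsewhere $t = u^{-q}$ is a time function, and $dy/dt = y - 1/t$,
$dz/dt = -z - 1/t$. Along a loop based at $t_0$ and winding $n$ times around $t = 0$, the variables $y$ and $z$ change by
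$-2\pi i n \rme^{t_0}$ and $-2\pi i n \rme^{-t_0}$. One of these numbers has modulus at least $2\pi |n|$. Hence a
solution that stays in the polydisc has $n = 0$, and it is then closed. The vector field is thus semicomplete. Yet its
Milnor number is $q+1$, and its formal central curve, on which $y = \sum_{j \geq 0} (-1)^j j! \, u^{q(j+1)}$, diverges.
For semicomplete saddle-nodes with generic eigenvalues, see \cite{Re}.}
\end{example}

In the rest of this section, $X$ is a semicomplete germ on $(\C^3,0)$ with $X(0) = 0$ and $DX(0)$ nilpotent. The maximal
ideal at the origin is denoted by $\mm$.

Take variables $s = (s_1, \ldots, s_d)$ and a divisor $\{s_1 \cdots s_r = 0\}$, with $1 \leq r \leq d$. For $a \in \Z^r$,
put $s^a = s_1^{a_1} \cdots s_r^{a_r}$ and $|a| = \sum a_i$. Inequalities between exponents are meant componentwise. Let
$\mathcal{A} = \C[[s]][(s_1 \cdots s_r)^{-1}]$. A formal vector field tangent to the divisor is called
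{\it logarithmic}. It has the form
\[
Z = \sum_{i \leq r} A_i \, s_i \frac{\partial}{\partial s_i} + \sum_{i > r} A_i \frac{\partial}{\partial s_i} \, , \qquad A_i \in \C[[s]] \, .
\]
The $A_i$ are its {\it logarithmic coefficients}, and we write $Z[0] = (A_1(0), \ldots, A_d(0))$. A vector of $\C^d$ is
said to be {\it positive} if it is a non-zero complex multiple of $(w,0)$, for some $w \in \R_{\geq 0}^r \setminus \{0\}$.

\begin{defnc}
A formal node of $X$ is a pair $(\Phi, Y)$ satisfying $Y(\Phi) = X \circ \Phi$, where
\begin{itemize}
\item[(a)] $\Phi : (\C^d,0) \to (\C^3,0)$ is a formal map whose components generate the ideal $(s^f)$, for some
$f \in \Z_{>0}^r$;
\item[(b)] $Y = s^b Y_0$, where $b \in \Z^r$, $Y_0$ is logarithmic and $Y_0[0]$ is positive.
\end{itemize}
\end{defnc}

\begin{lema}\label{lemmab}
For every formal node, all entries of $b$ are strictly positive.
\end{lema}

\begin{proof}
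Since $Y_0[0]$ is positive, $Y$ takes a unit times $s^g$ to a unit times $s^{g+b}$, whenever $g \in \Z_{>0}^r$. Choose a
coordinate $\ell$ on $\C^3$ such that $\ell \circ \Phi$ is a unit times $s^f$. From $X(\ell) \in \mm$ we get $b \geq 0$.
It follows that $X^3(\ell) \circ \Phi$ is a unit times $s^{f+3b}$. As $DX(0)$ is nilpotent, $X^3(\ell) \in \mm^2$.
Therefore $3b \geq f$.
\end{proof}

After multiplying $X$ and $Y$ by a constant, a given formal node can thus be normalized so that
\begin{equation}\label{normal}
Y_0[0] = (-w,0) \, , \qquad \langle b, w \rangle = 1 \, .
\end{equation}
The variational equation along the node is $Y(\xi) = (DX \circ \Phi) \, \xi$. For $G \in {\rm GL}_3(\mathcal{A})$, the
substitution $\xi = G \eta$ turns it into $Y(\eta) = \Lambda \eta$, where
\begin{equation}\label{gauge}
\Lambda = G^{-1} (DX \circ \Phi) \, G - G^{-1} Y(G) \, .
\end{equation}
The next proposition forbids one or two exponentials of order less than~$1$ among the solutions of this equation.

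\begin{prop}\label{propwild}
Let $(\Phi,Y)$ be a formal node satisfying~(\ref{normal}). There is no $G \in {\rm GL}_3(\mathcal{A})$ for which
\[
\Lambda = \begin{pmatrix} s^b B & * \\ 0 & T \end{pmatrix} \, ,
\]
where $B$ has entries in $\C[[s]]$ and $T$ is an upper triangular matrix of size $m \in \{1,2\}$ such that:
\begin{itemize}
\item[(1)] the diagonal entries of $T$ are $g_j s^{b - c_j}$, where $g_j$ is a unit of $\C[[s]]$,
$c_j \in \Z_{\geq 0}^r \setminus \{0\}$ and $k_j := \langle c_j, w \rangle < 1$;
\item[(2)] if $m = 2$, then $d = 1$ and $c_1 \geq c_2$.
\end{itemize}
\end{prop}

\begin{proof}
Suppose that such a $G$ exists. Since $0 \leq k_j < 1$, we can fix $\kappa \in (0,1/2)$ with $0 < |k_j - \kappa| < 1/2$
for all $j$. For $\theta \in [-\pi,\pi]$, set
\[
\sigma(\theta) = i\theta - \frac{1}{\kappa} \log \cos (\kappa \theta) \, , \qquad \text{so that} \qquad
\sigma'(\theta) = \frac{i \, \rme^{-i\kappa\theta}}{\cos (\kappa\theta)} \, .
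\]
The path $\rme^{\sigma}$ is closed, and our time loop will be close to a large multiple of it. Given $S \in \C^r$ with all
$|S_i| = 1$, put
\[
l_j(\theta) = g_j(0) \, S^{-c_j} \, \rme^{k_j \sigma(\theta)} \sigma'(\theta) \, .
\]

\smallbreak

{\bf Claim:} $S$ can be chosen so that ${\rm Re}\, l_1$ has no zero on $[-\pi,\pi]$ and, if $m = 2$, so that
${\rm Re}\, l_2$ has at most one zero, at which its derivative is negative.

\smallbreak

Indeed, ${\rm Re}\, l_j$ is a positive function times $\cos(\beta_j + (k_j - \kappa)\theta)$, where
$\beta_j = \arg (g_j(0) S^{-c_j}) + \pi/2$. The argument of the cosine ranges over an interval centered at $\beta_j$ and of
length less than $\pi$. As $c_1 \neq 0$, we may arrange that $\beta_1 \in \pi\Z$, which gives the first assertion. Let
$m = 2$. Then ${\rm Re}\, l_2$ has at most one zero, and it is simple. It has a zero with positive derivative exactly when
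$\beta_2$ belongs, modulo $2\pi$, to a certain closed interval of length less than $\pi$. Multiplying $S$ by
$\rme^{-i\pi/c_1}$ adds $\pi$ to $\beta_1$ and adds $\pi c_2/c_1 \in (0,\pi]$ to $\beta_2$. The gaps between the forbidden
intervals are longer than $\pi$, so that $\beta_2$ falls into one of them after finitely many such steps. This proves the
claim.

\smallbreak

We next build an approximate solution over a closed time path. Fix a large integer $N$. Replace by their Taylor
polynomials of degree $N$ the components of $\Phi$, the logarithmic coefficients of $Y_0$, the entries of $B$, the units
$g_j$, and the numerators of the entries of $G$ and of the remaining entries of $\Lambda$. The notation is kept unchanged.
Below, $\eps > 0$ tends to zero and $C$ stands for various exponents {\it that do not depend on $N$}. The constants implicit
in $O(\cdot)$ may depend on $N$.

Let $s(\tau)$ be the solution of $ds/d\tau = Y_0(s)$ with $s(0) = (\eps S, 0)$. On a fixed disc containing the image of
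$\sigma$ in its interior, we have
\begin{equation}\label{slow}
s(\tau) = O(\eps) \, , \qquad s_i(\tau) = \eps S_i \rme^{-w_i \tau} (1 + O(\eps)) \quad (i \leq r) \, ,
\end{equation}
with error terms holomorphic in $(\tau,\eps)$. Hence
\[
\eps^{|b|} S^b \int_0^{\tau} s^{-b} \, d\tau = \rme^{\tau} - 1 + O(\eps) \, .
\]
For small $\delta \in \C$ put $\sigma_\delta(\theta) = \sigma(\theta) + \delta\theta$ and
$t(\theta) = \int_0^{\sigma_\delta(\theta)} s^{-b} d\tau$. The equation $t(\pi) = t(-\pi)$ reads
$\sinh(\pi\delta) + O(\eps) = 0$, and the implicit function theorem provides a solution $\delta = O(\eps)$. With this
choice the path $t$ is closed. From now on, all functions of $s$ are evaluated at $s(\sigma_\delta(\theta))$, a path
that satisfies $s' = t' Y(s)$.

Put $\gamma = \Phi(s) = O(\eps)$. By~(\ref{slow}), the quantities $t'$, $\Lambda$, $G$ and $G^{-1}$ are $O(\eps^{-C})$. The
formal identities $Y(\Phi) = X \circ \Phi$ and~(\ref{gauge}) give
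\begin{equation}\label{approx}
\gamma' = t' X(\gamma) + O(\eps^{N-C}) \, , \qquad G' = t' \big( DX(\gamma) G - G \Lambda \big) + O(\eps^{N-C}) \, .
\end{equation}

Let us check that $d/d\theta - t'\Lambda$ has a right inverse $K$ whose norm on $C^0([-\pi,\pi], \C^3)$ is $O(\eps^{-C})$.
Denote by $\lambda_j = \sigma_\delta' \, g_j s^{-c_j}$ the diagonal entries of $t'T$. By~(\ref{slow}),
$\eps^{|c_j|} \lambda_j$ tends to $l_j$ in the $C^1$ norm. The claim then yields points $\theta_j \in [-\pi,\pi]$ such that
${\rm Re}\, \lambda_j > 0$ for $\theta < \theta_j$ and ${\rm Re}\, \lambda_j < 0$ for $\theta > \theta_j$. Following a
classical device of asymptotic integration, cf. \cite{L}, we solve $v' = \lambda_j v + \varphi$ by
\[
v(\theta) = \int_{\theta_j}^{\theta} \exp \Big( \int_{\vartheta}^{\theta} \lambda_j \Big) \varphi(\vartheta) \, d\vartheta \, .
\]
The exponential has modulus at most~$1$, so that $\|v\| \leq 2\pi \|\varphi\|$. The other diagonal block of $t'\Lambda$
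is $\sigma_\delta' B$. It is bounded, so the corresponding initial value problem has a bounded solution operator. Solving the
triangular system from the last row upwards, we obtain $K$.

The substitution $x = \gamma + G\eta$ transforms $x' = t'X(x)$ into $\eta' = t'\Lambda\eta + P(\theta,\eta)$. By~(\ref{approx}) and
Taylor's formula,
\[
P(\theta,0) = O(\eps^{N-C}) \, , \qquad \partial_\eta P(\theta,\eta) = O(\eps^{N/2-C}) \quad \text{for } |\eta| \leq \eps^{N/2} \, .
\]
If $N$ is large and $\eps$ is small, the map $\eta \mapsto K P(\cdot,\eta)$ is therefore a contraction of the ball of radius
$\eps^{N/2}$. Its fixed point $\eta$ gives an actual solution $x = O(\eps)$ over the closed path $t$. The solutions of the
variational equation along $x$ are $\xi = G\zeta$, where
\begin{equation}\label{linear}
\zeta' = (t'\Lambda + H) \zeta \, , \qquad H(\theta) = \partial_\eta P(\theta, \eta(\theta)) = O(\eps^{N/2-C}) \, .
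\end{equation}

It remains to contradict~(\ref{variation}). Name the endpoints of $[-\pi,\pi]$ as $\theta_-$ and $\theta_+$, in such a way
that ${\rm Re} \int_{\theta_-}^{\theta} \lambda_1$ decreases as $\theta$ goes from $\theta_-$ to $\theta_+$. Its value at
$\theta_+$ is at most $-{\rm const}/\eps$, since $|c_1| \geq 1$. Define a solution $\zeta_0$ of $\zeta' = t'\Lambda\zeta$ as
follows. Its component associated with $\lambda_2$, if any, is zero. Its component associated with $\lambda_1$ is
$\exp \int_{\theta_-}^{\theta} \lambda_1$. Its first $3 - m$ components vanish at $\theta_+$. Then
\[
\|\zeta_0\| = O(\eps^{-C}) \, , \qquad |\zeta_0(\theta_-)| \geq 1 \, , \qquad \zeta_0(\theta_+) = O(\eps^N) \, .
\]
The function $\zeta = ({\rm Id} - KH)^{-1} \zeta_0$ solves~(\ref{linear}), and $\zeta - \zeta_0 = O(\eps^{N/2-C})$.
By~(\ref{variation}), $G\zeta$ takes the same value at both endpoints. Thus
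\[
1/2 \leq |\zeta(\theta_-)| = |G(\theta_-)^{-1} G(\theta_+) \zeta(\theta_+)| = O(\eps^{N/2-C}) \, ,
\]
which is absurd for $N$ large and $\eps \to 0$.
\end{proof}

A {\it formal separatrix} is a non-zero $\Phi \in (u\C[[u]])^3$ such that $X \circ \Phi = h \Phi'$ for some
$h \in \C((u))$. It is called convergent if it converges after a formal change of parameter. Two classical results are
needed to deal with these curves.

The first is the Hukuhara-Turrittin theorem, cf. \cite{B}. Consider a system $u\xi' = A\xi$ over $\C((u))$. After a
substitution $u \mapsto u^q$, a change $\xi = G\eta$ with $G \in {\rm GL}_3(\C((u)))$ brings it to the form
$u\eta' = (Q + L)\eta$. Here $Q$ is diagonal with entries $Q_j \in u^{-1}\C[u^{-1}]$, and $L$ is a constant upper
triangular matrix commuting with $Q$. The pole order of each $Q_j$ is at most $q$ times that of $A$. The second is the
Briot-Bouquet theorem for systems, cf. \cite{G-S}: if $F$ is holomorphic near the origin, then every formal power series
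solution of $u\zeta' = F(u,\zeta)$ with $\zeta(0) = 0$ converges.

\begin{proof}[Proof of Theorem~\ref{teoformal}]
Let $\Phi$ be a formal separatrix. Since the singular point is isolated, $X \circ \Phi \neq 0$. Thus $h$ is a unit times
$u^{b+1}$, and $(\Phi, h \, \partial/\partial u)$ is a formal node with $d = r = 1$. By Lemma~\ref{lemmab}, $b \geq 1$. After a
formal change of parameter we may assume that $h = u^{b+1}/(1 + \rho u^b)$. In particular $h$ converges, and this is
preserved by the substitutions $u \mapsto u^q$ made below, under which $b$ is multiplied by $q$.

Consider the variational equation $u\xi' = (u/h) (DX \circ \Phi) \xi$, in linear coordinates where $DX(0)$ is strictly
upper triangular. Substitute $u^3$ for $u$ and apply the change ${\rm diag}(1,u,u^2)$. The conjugate of $DX \circ \Phi$ then
vanishes at $u = 0$, so that the pole order of the system becomes smaller than $b$. Hence, in the Hukuhara-Turrittin form,
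every non-zero $Q_j$ has a pole of order $c_j$ with $0 < c_j < b$.

The series $X \circ \Phi$ is a non-zero solution of the variational equation, while a block with $Q_j \neq 0$ has no non-zero
solution over $\C((u))$. So at most two of the $Q_j$ are different from zero. Place the block with $Q_j = 0$ first, and
arrange the others by decreasing pole order. If $Q \neq 0$, then $\Lambda = (h/u)(Q + L)$ has the form excluded by
Proposition~\ref{propwild}, with $k_j = c_j/b$. We conclude that $Q = 0$.

Let $G$ be the total change of unknowns, and let $\Phi_*$, $G_*$ be the truncations of $\Phi$, $G$ at order $N'$, where
$N' \gg N \gg 0$. Write $\Phi = \Phi_* + u^N G_* \zeta$. Then $\zeta$ is a formal power series with $\zeta(0) = 0$, and
\[
u\zeta' = -N\zeta + \frac{u}{h} \, G_*^{-1} \Big( u^{-N} \big( X(\Phi_* + u^N G_* \zeta) - h\Phi_*' \big) - h G_*' \zeta \Big) \, .
\]
On the right side, the part of degree~$0$ in $\zeta$ is $O(u^{N'-N-C})$, the linear part is $L - N + O(u^{N'-C})$, and the
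remainder is $O(u^{N-C})$, with $C$ independent of $N$ and $N'$. The right side is thus holomorphic near the origin. By the
Briot-Bouquet theorem $\zeta$ converges, and so does $\Phi$.
\end{proof}

Proposition~\ref{propwild} does not require the singular point to be isolated. Applied along the $x$-axis, it shows that
$x^2 \partial/\partial x + xz \, \partial/\partial y + (y - xz) \partial/\partial z$ is not semicomplete, although this
vector field is stated in the arXiv version of \cite{R-R2} to extend to a complete one. The matter can be checked directly.
With $x = -1/t$, the system reduces to $z = -t \, dy/dt$ and $t \, d^2y/dt^2 + y = 0$. The last equation has a solution
with a logarithm at $t = 0$, and small multiples of this solution fail to close up over a large circle.

\section{Construction of a separatrix}\label{construction}

Until the proof of Theorem~\ref{teosep}, we assume that $X$ is semicomplete, that its singular point is isolated, that
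$DX(0)$ is nilpotent and, aiming at a contradiction, that {\it $X$ has no separatrix}. By Theorem~\ref{teoformal}, it has no
formal separatrix either. We use the following resolution theorem, which builds on \cite{P}.

\begin{teo}[McQuillan-Panazzolo \cite{MQ-P}]\label{teores}
Let $\fol$ be a holomorphic foliation by curves on a complex threefold $M_0$. Over a neighborhood of any compact subset of
$M_0$, there is a proper modification $M \to M_0$, with $M$ a smooth orbifold, which is an isomorphism away from the singular set
of $\fol$ and has the following property. In orbifold charts, the transform of $\fol$ is generated by holomorphic vector
fields whose linear part at each of their zeros is not nilpotent.
\end{teo}

Apply this theorem to the blow-up of $\C^3$ at the origin. We obtain a proper map $\Pi$ from $M$ onto a neighborhood of the
origin, which is an isomorphism away from the compact divisor $E = \Pi^{-1}(0)$. The lift of $X$ is denoted by
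$\widetilde{X}$. Every component of $E$ is invariant, since a leaf transverse to $E$ would project onto a separatrix.

Observe that a local generator $Z$ lifts holomorphically under a blow-up with smooth invariant center, and that the lift
again has non-nilpotent linear part at its zeros. Indeed, the induced injection of completed local rings intertwines the
semisimple parts of the two derivations. The centers of the canonical embedded resolution of $E$ are preserved by all local
automorphisms of $(M,E)$, see \cite{B-M}. Hence they are well defined on the orbifold and invariant under the local flows of
the generators. We may therefore assume that $E$ has normal crossings.

Thus each $p \in E$ is the center of an orbifold chart, with finite group $\Gamma$ and coordinates $(x_1,x_2,x_3)$, in which:
\begin{itemize}
\item[(a)] $E = \{x_1 \cdots x_r = 0\}$, and the components of $\Pi$ generate an ideal $(x^f)$ with $f \in \Z_{>0}^r$;
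\item[(b)] away from $E$, the map $\Pi$ is a local biholomorphism whose fibers are the orbits of $\Gamma$;
\item[(c)] $\widetilde{X} = x^a Z$, where $a \in \Z^r$ and $Z$ is a holomorphic logarithmic vector field whose zeros lie in
$E$ and have non-nilpotent linear part.
\end{itemize}
These properties persist when a zero of $Z$ is blown up. We write $Z[p]$ for the value at $p$ of the logarithmic
coefficients of $Z$.

A point $p \in E$ will be called {\it balanced} if there is a germ of logarithmic $1$-form
\[
\omega = \sum_{i \leq r} \omega_i \frac{dx_i}{x_i} + \sum_{i > r} \omega_i \, dx_i \, ,
\]
with holomorphic coefficients, such that $\omega(Z) = 0$ and whose residues satisfy ${\rm Re}\, \omega_i(p) > 0$ for all
$i \leq r$. The index argument is the following.

\begin{lema}\label{lemmaindex}
Some point of $E$ is not balanced.
\end{lema}

\begin{proof}
Suppose that all points are balanced. The conditions imposed on $\omega$ are convex and remain valid near $p$. Average the
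local forms over the groups $\Gamma$ and glue them by a partition of unity. This gives a logarithmic $(1,0)$-form $\omega$ with
$C^\infty$ coefficients near $E$, such that $\omega(\widetilde{X}) = 0$ and whose residues have positive real part
everywhere on $E$.

By (a), $\alpha = \partial \log \|\Pi\|^2$ is also a logarithmic $(1,0)$-form with $C^\infty$ coefficients, and its residues are
the numbers $f_i > 0$. Near each $p \in E$, the vector field $R = \sum_{i \leq r} x_i \partial/\partial x_i$ therefore satisfies
\[
{\rm Re}\, \omega(R) > 0 \, , \qquad {\rm Re}\, \alpha(R) > 0 \, .
\]
These conditions are convex as well. Averaging and gluing again, we get a $C^\infty$ vector field $R$ of type $(1,0)$ that
satisfies them near all of $E$.

Now regard $R$ and $X$ as maps from a small sphere around the origin to $\C^3 \setminus \{0\}$. The second inequality says
that $R$ points outwards, so that it has degree~$1$. Since $\omega(X) = 0$ and $\omega(R) \neq 0$, the segment joining $X$ to
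$R$ avoids zero. Hence $X$ has degree~$1$ too. This degree is the Milnor number of $X$, cf. \cite{C-LN-S}, which equals~$1$
only if $DX(0)$ is invertible. This contradicts the nilpotency of $DX(0)$.
\end{proof}

We shall see that, after finitely many further blow-ups, all points are nevertheless balanced. The first case rests on
the familiar fact that semicompleteness forces periodicity of a local flow, cf. \cite{G-R}, \cite{Gu-R}.

\begin{lema}\label{lemmapositive}
There is no $p \in E$ at which $Z[p]$ is positive.
\end{lema}

\begin{proof}
At such a point, $(\Pi, x^a Z)$ is a formal node. We may then assume that $Z[p] = (-w,0)$ and $\langle a,w \rangle = 1$. Let
$\psi_\tau$ be the flow of $Z$, which fixes $p$ and is defined near $p$ for $\tau$ in any given disc. For $i \leq r$ we have
$x_i \circ \psi_\tau = x_i v_i(\tau,x)$, with $v_i(\tau,p) = \rme^{-w_i\tau}$. The time taken by $\widetilde{X}$ to go from
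$x \notin E$ to $\psi_\tau(x)$ is $x^{-a} \Theta(\tau,x)$, where
\[
\Theta(\tau,x) = \int_0^\tau \prod_{i \leq r} v_i^{-a_i} \, d\tau \, , \qquad \Theta(\tau,p) = \rme^\tau - 1 \, .
\]
So there is a holomorphic function $\tau(x)$ with $\tau(p) = 2\pi i$ and $\Theta(\tau(x),x) = 0$. Semicompleteness implies
that the map $g(x) = \psi_{\tau(x)}(x)$ satisfies $\Pi \circ g = \Pi$. By (b) and the identity theorem, $g \in \Gamma$. Let $q$ be
the order of $g$ and put $P = \sum_{j=0}^{q-1} \tau \circ g^j$. Then $\psi_{P(x)}(x) = x$ and $P(p) = 2\pi i q$. The periods of a
non-constant orbit are discrete, so $P$ is constant along the orbits. Consequently the flow $\psi^1$ of $Z_1 = PZ/2\pi i$ has
period $2\pi i$.

The linear part of $Z_1$ is thus diagonalizable, with integer eigenvalues $n_j$. For $j \leq r$ the form $dx_j$ is an
eigenvector with $n_j = -q w_j$, and we choose the other coordinates so that their differentials are eigenvectors too. The
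averages
\[
\tilde{x}_j = \frac{1}{2\pi} \int_0^{2\pi} \rme^{-i n_j \theta} \, x_j \circ \psi^1_{i\theta} \, d\theta
\]
are coordinates in which $Z_1 = \sum n_j \tilde{x}_j \partial/\partial \tilde{x}_j$. For $j \leq r$, $\tilde{x}_j$ is a unit times
$x_j$. For small $\delta \neq 0$, consider in these coordinates the curve
\[
u \longmapsto (\delta u^{q w_1}, \ldots, \delta u^{q w_r}, 0, \ldots, 0) \, .
\]
It is holomorphic and invariant, and it meets $E$ exactly for $u = 0$. Its image under $\Pi$ is a separatrix of $X$, contrary
to our assumption.
\end{proof}

\begin{lema}\label{lemmalinear}
Let $V$ be a holomorphic (resp. formal) logarithmic vector field on $(\C^d,0)$ such that $V[0]$ is neither zero nor
positive. Then $V$ is annihilated by a holomorphic (resp. formal) logarithmic $1$-form whose residues at $0$ have positive real
part.
\end{lema}

\begin{proof}
Let $F \subset \C^d$ be the annihilator of $V[0]$. Suppose that the linear subspace
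$\{({\rm Re}\, \omega_1, \ldots, {\rm Re}\, \omega_r) : \omega \in F\}$ of $\R^r$ misses the open positive orthant. By
separation, it is orthogonal to some $w \in \R_{\geq 0}^r \setminus \{0\}$. As $F$ is a complex subspace, it then annihilates
$(w,0)$. Hence $V[0]$ is positive, which is excluded.

There is thus a logarithmic form $\omega^0$ with constant coefficients, whose residues have positive real part, such that
$\omega^0(V)$ vanishes at $0$. Since $V[0] \neq 0$, there is also a logarithmic form $\omega^1$ with $\omega^1(V) = 1$. The form
$\omega^0 - \omega^0(V) \, \omega^1$ is as required.
\end{proof}

By the last two lemmas, every point outside the compact set
\[
\Sigma = \{ p \in E : Z[p] = 0 \}
\]
is balanced. Let $p \in \Sigma$. Then $Z(p) = 0$, and $dx_1, \ldots, dx_r$ are eigenvectors of the linear part for the
eigenvalue zero. By (c), $p$ is a saddle-node with one or two non-zero eigenvalues. If there were two, the Poincar\'e-Dulac normal
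form would provide a formal invariant curve tangent to the kernel of the linear part. This curve is transverse to $E$, and
its image would be a formal separatrix of $X$. So there is exactly one non-zero eigenvalue.

The Poincar\'e-Dulac normal form now gives a formal function $y$, vanishing at $p$, such that
\begin{equation}\label{central}
dy(p) \neq 0 \qquad \text{and} \qquad Z(y) = {\rm unit} \cdot y \, .
\end{equation}
For any such $y$, the form $dy(p)$ is an eigenvector for the non-zero eigenvalue. Hence there are formal coordinates
$(s_1,s_2,y)$ with $s_i = x_i$ for $i \leq r$. The formal surface $W = \{y = 0\}$ is invariant and $Z|_W$ is logarithmic.

Let $I$ be the ideal sheaf generated by the logarithmic coefficients of $Z$. It does not depend on the coordinates. By (c)
and the Nullstellensatz, $I_p$ contains a power of $x_1 \cdots x_r$. By~(\ref{central}), its completion $\widehat{I}_p$ contains
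$y$, and $\widehat{I}_p/(y)$ is the ideal of logarithmic coefficients of $Z|_W$. In particular $Z|_W \neq 0$. Since $y$ has
order~$1$ and $I_p$ is a proper ideal, $y$ belongs to a minimal system of generators of $\widehat{I}_p$.

We say that $p \in \Sigma$ is {\it prepared} if $I_p$ is generated by two elements. By the preceding, this means that
$\widehat{I}_p/(y)$ is principal, in which case it is generated by a monomial. In other words, $p$ is prepared if and only if
\begin{equation}\label{prepared}
Z|_W = s^c \, V \, , \qquad V \text{ logarithmic} \, , \quad V[0] \neq 0 \, , \quad c \in \Z_{\geq 0}^r \setminus \{0\} \, .
\end{equation}

\begin{lema}\label{lemmaprepare}
After finitely many blow-ups of points, all points of $\Sigma$ are prepared.
\end{lema}

\begin{proof}
Let $p \in \Sigma$. As the linear part of $Z$ is not zero, $I_p$ contains the equation of a smooth surface. A coherent ideal on
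a smooth surface is principal away from isolated points. So $I$ is generated by two elements at every point of a punctured
neighborhood of $p$. By compactness, only finitely many points of $\Sigma$ are not prepared.

Blow up these points and repeat the operation. If the process never ends, K\"onig's lemma gives an infinite sequence
$p_0, p_1, \ldots$ of points of the successive sets $\Sigma$, none of them prepared, with $p_{j+1}$ on the exceptional divisor of
the blow-up of $p_j$. Let $y$ and $W$ be attached to $p_0$ as above. At a point of the new divisor that is not on the strict
transform of $W$, the function $y$ is an equation of this divisor. By~(\ref{central}), such a point is not in $\Sigma$. Thus
$p_1$ lies on the strict transform of $W$. The latter is defined by $y_1 = y/\ell$, where $\ell$ is an equation of the new
divisor, and
\[
Z(y_1)/y_1 = Z(y)/y - Z(\ell)/\ell \, .
\]
The last term vanishes at $p_1 \in \Sigma$. Hence $y_1$ satisfies~(\ref{central}) at $p_1$. By induction, the $p_j$ form a
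sequence of infinitely near points of $W$, and the strict transform of $W$ can serve as the surface attached to $p_j$.

Seidenberg's theorem \cite{S}, which holds for formal vector fields, asserts that for large $j$ the foliation induced on
this surface is regular or reduced at $p_j$. In the reduced case it has a non-zero eigenvalue and two transverse formal
invariant curves. Let $V_0$ be a generator of this foliation with coprime components. Since $X$ has no formal separatrix, all
formal invariant curves of $V_0$ lie in $E$.

If $V_0$ is reduced, its two invariant curves must then be $\{s_1 = 0\}$ and $\{s_2 = 0\}$, with $r = 2$, and we put $V = V_0$.
If $V_0$ is regular, its leaf is a branch of the divisor, say $\{s_1 = 0\}$, and $V_0(s_2)$ is a unit. We then put $V = V_0$
if $r = 1$ and $V = s_2 V_0$ if $r = 2$. In all cases $V$ is logarithmic and $V[0] \neq 0$. Therefore $Z|_W$ is the product of
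$V$ by a power series, and its logarithmic coefficients generate a principal ideal. So $p_j$ is prepared, a contradiction.
\end{proof}

\begin{lema}\label{lemmasaddlenode}
Every prepared point of $\Sigma$ is balanced.
\end{lema}

\begin{proof}
Write $Z|_W = s^c V$ as in~(\ref{prepared}).

\smallbreak

{\bf Claim:} $V[0]$ is not positive.

\smallbreak

Otherwise $\Phi = \Pi|_W$ and $Y = s^b V$, with $b = a + c$, form a formal node, which we normalize as in~(\ref{normal}). For
$j = 1,2$, let $F_j = s_j \partial/\partial s_j$ if $j \leq r$ and $F_j = \partial/\partial s_j$ if $j > r$. Let
$F_3 = \partial/\partial y$, and let $G$ be the matrix with columns $F_j(\Pi)|_W$. By (b), the Jacobian determinant of $\Pi$ is a
unit times a monomial in $x_1, \ldots, x_r$. The same then holds for $\det G$, so that $G \in {\rm GL}_3(\mathcal{A})$.
Applying $F_j$ to the identity $\widetilde{X}(\Pi) = X \circ \Pi$, we find
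\[
(DX \circ \Pi) \, F_j(\Pi) - \widetilde{X}(F_j(\Pi)) = [F_j, \widetilde{X}](\Pi) \, .
\]
Thus the $j$-th column of the matrix~(\ref{gauge}) consists of the coordinates of $[F_j,\widetilde{X}]|_W$ in the frame
$F_1, F_2, F_3$. For $j = 1,2$, this bracket is $[F_j, s^b V]$, which is $s^b$ times a logarithmic vector field on $W$. For
$j = 3$, its last coordinate is a unit times $s^a = s^{b-c}$, by~(\ref{central}). Hence $\Lambda$ has the shape considered in
Proposition~\ref{propwild}, with $m = 1$.

To check that $\langle c,w \rangle < 1$, take traces in~(\ref{gauge}):
\[
{\rm tr}\, \Lambda = ({\rm div}\, X) \circ \Phi - Y(\det G)/\det G \, .
\]
The last term is a multiple of $s^b$, and ${\rm div}\, X \in \mm$ because $DX(0)$ is nilpotent. It follows that $s^a$ belongs
to the ideal $(s^f, s^b)$ of $\C[[s]]$, so that $a \geq f$ or $a \geq b$. The second option is impossible since $c \neq 0$.
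Therefore $\langle c,w \rangle = 1 - \langle a,w \rangle < 1$. This contradicts Proposition~\ref{propwild} and proves the claim.

\smallbreak

Lemma~\ref{lemmalinear} now provides a formal logarithmic form $\omega_W$ in the variables $s_1, s_2$, which annihilates $V$ and
whose residues have positive real part. View it as a form in $(s_1,s_2,y)$. The function $\omega_W(Z)$ vanishes on $W$, so it is
divisible by $Z(y)$. The formal logarithmic form
\[
\widehat{\omega} = \omega_W - \frac{\omega_W(Z)}{Z(y)} \, dy
\]
annihilates $Z$ and has the same residues at $p$ as $\omega_W$. In the coordinates $(x_1,x_2,x_3)$, it is a formal linear relation
among the logarithmic coefficients of $Z$, which are convergent. By flatness of $\C[[x]]$ over $\C\{x\}$, we can write
$\widehat{\omega} = \sum h_k \omega^k$, with formal functions $h_k$ and convergent relations $\omega^k$. The form
$\sum h_k(p) \, \omega^k$ shows that $p$ is balanced.
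\end{proof}

The statements of the Introduction follow quickly from these lemmas.

\begin{proof}[Proof of Theorem~\ref{teosep}]
Suppose first that $DX(0)$ is not nilpotent. Let $\lambda$ be an eigenvalue of maximal modulus and $v$ an eigenvector for it.
No $j\lambda$ with $j \geq 2$ is an eigenvalue, so the equation $\lambda u \Phi' = X(\Phi)$ has a formal solution
$\Phi = uv + O(u^2)$. It converges by the Briot-Bouquet theorem, and it is a separatrix.

Suppose now that $DX(0)$ is nilpotent and that there is no separatrix. Take a model $(M,E)$ as in Lemma~\ref{lemmaprepare}. The
points of $E \setminus \Sigma$ are balanced by Lemmas~\ref{lemmapositive} and~\ref{lemmalinear}, and those of $\Sigma$ are
balanced by Lemma~\ref{lemmasaddlenode}. This contradicts Lemma~\ref{lemmaindex}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{teoghys} and Corollary~\ref{cororational}]
For both statements we may assume that $DX(0)$ is nilpotent. Take any separatrix, at least one being provided by
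Theorem~\ref{teosep}, and let $\Phi$ be an injective parametrization of it, of order $f \geq 1$. Write $X \circ \Phi = h\Phi'$. By
Lemma~\ref{lemmab}, $h$ has order at least~$2$. As $\Phi$ is injective, $h \, \partial/\partial u$ is semicomplete. We can
therefore choose the parameter so that $h = u^2$.

If $X$ has order $\nu$ at the origin, the identity $u^2 \Phi' = X \circ \Phi$ gives $f + 1 \geq \nu f$. Hence $\nu \leq 2$, and
$\nu = 2$ forces $f = 1$. This proves Theorem~\ref{teoghys}.

Finally, let $X$ be complete. The solution $t \mapsto \Phi(-1/t)$, defined for large $|t|$, extends to all of $\C$. It is also
holomorphic at $t = \infty$, where its value is the singular point. We obtain a non-constant holomorphic map defined on the
Riemann sphere, whose image is the required rational curve. A Stein manifold contains no such curve.
\end{proof}

\end{document}
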